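\documentclass[12pt]{amsproc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[lmargin=1.1in,rmargin=1.1in,tmargin=1in,bmargin=1in]{geometry}

\newtheorem{theoremABC}{Theorem}
\renewcommand{\thetheoremABC}{\Alph{theoremABC}}
\newtheorem{corollaryABC}[theoremABC]{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\bbi}{{\bf i}}
\newcommand{\bbj}{{\bf j}}
\newcommand{\bbk}{{\bf k}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ad}{ad}
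\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}

\title[Universality for Chern-Simons functions]{Universality for the Chern-Simons functions\\ of homology 3-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which singularities occur in the $SU(2)$ Chern-Simons functions of homology 3-spheres. Up to stable equivalence, they are exactly the singularities of polynomials with integer coefficients. We also show that every compact real algebraic set is homeomorphic to a union of components of the critical set. The homology spheres can be taken to be hyperbolic. It follows that the universality theorem of Kapovich and Millson holds for homology spheres at the level of reduced varieties, and fails for them at the level of schemes.
\end{abstract}
\maketitle

\section{Introduction}

This article answers the question of how degenerate the $SU(2)$ Chern-Simons function $c_M$ of an integral homology 3-sphere $M$ can be. Boden, Herald and Kirk \cite{BHK} showed that $c_M$ need not be Morse-Bott. They found one homology sphere with an isolated critical point whose Zariski tangent space has dimension two, and another whose critical set is not a manifold. They left open the question, raised in \cite[Question 8.2]{KM}, of whether arbitrary singularities occur. We show that every singularity of a polynomial with integer coefficients occurs, and that no others do.

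\medskip

We regard $G=SU(2)$ as the unit quaternions and its Lie algebra $\fg$ as the pure quaternions, with the Euclidean inner product. For a closed oriented 3-manifold $M$, write $\chi^*(M)$ for the space of conjugacy classes of irreducible representations $\rho\colon\pi_1(M)\to G$. This is the critical set of $c_M$, and it is compact when $M$ is a homology sphere. Write $\fg_\rho$ for the local system $\ad\rho$. It is convenient to rescale $c_M$ by a factor of $\pm2\pi^2$ and work with
$$\CS(A)=\int_M \tfrac12\langle A\wedge dA\rangle+\tfrac16\langle A\wedge[A\wedge A]\rangle ,$$
whose first variation is $\int_M\langle F_A\wedge\dot A\rangle$.

Near a critical point, $\CS$ reduces to a function of finitely many variables. Let $A_0$ be flat with irreducible holonomy $\rho$. Connections in Coulomb gauge have the form $A_0+h+b$, with $h\in H^1(M;\fg_\rho)$ harmonic and $b$ coexact. For small $h$ there is a unique small $b(h)$ at which $\CS$ is critical in the $b$ directions. The {\em Kuranishi function}
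$$S_\rho(h)=\CS(A_0+h+b(h))-\CS(A_0)$$
is a real analytic germ on $H^1(M;\fg_\rho)$ with no terms of degree less than three. Holonomy identifies the analytic space defined by its partial derivatives with the germ at $[\rho]$ of the character scheme, and the complexification of this space is the germ of the $SL_2(\CC)$ character scheme (see \cite{GM,MMR}). In particular, $c_M$ is Morse-Bott exactly when every $S_\rho$ is identically zero.

Two real analytic germs are {\em stably equivalent} if, after adding constants and non-degenerate quadratic forms in new variables, they differ by an analytic change of coordinates. Stably equivalent germs have isomorphic critical loci, nilpotents included.

\begin{theoremABC}\label{main}\hfill
\begin{enumerate}
\item Let $P$ be a polynomial with integer coefficients and let $p$ be a real critical point of $P$. There exist a hyperbolic homology 3-sphere $M$ and $[\rho]\in\chi^*(M)$ such that $S_\rho$ is stably equivalent to the germ of $P$ at $p$.
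\item Conversely, for every closed oriented 3-manifold $M$ and every $[\rho]\in\chi^*(M)$, the germ $S_\rho$ is stably equivalent to the germ of a polynomial with integer coefficients at a real critical point.
\item A compact space is homeomorphic to a union of components of $\chi^*(M)$ for some homology 3-sphere $M$ if and only if it is homeomorphic to a union of components of a real algebraic set. One can take $M$ to be hyperbolic.
\end{enumerate}
\end{theoremABC}

The critical point in Part (1) need not be isolated.

\begin{corollaryABC}\label{cor}\hfill
\begin{enumerate}
\item For every $d\ge1$ there is a hyperbolic homology sphere $M$ such that $\chi^*(M)$ has an isolated point with $d$-dimensional Zariski tangent space.
\item Let $X$ be an affine scheme of finite type over $\QQ$ and $p$ a real point of $X$. There exist a hyperbolic homology sphere $M$ and $[\rho]\in\chi^*(M)$ such that the reduced analytic germ of the $SL_2(\CC)$ character variety at $[\rho]$ is isomorphic to that of $X(\CC)$ at $p$.
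\item If $M$ is closed and orientable and $[\rho]\in\chi^*(M)$, then the germ of the $SL_2(\CC)$ character scheme at $[\rho]$ is not isomorphic to the product of $\Spec\CC[y_1,y_2]/(y_1,y_2)^2$ with a smooth germ.
\end{enumerate}
\end{corollaryABC}

Kapovich and Millson \cite{KM} proved that the germ of any scheme over $\QQ$ at a rational point occurs, after multiplication by a smooth factor, in the character scheme of some closed 3-manifold at an irreducible $SU(2)$ representation. Corollary \ref{cor} shows that this statement becomes false for homology spheres, and indeed for orientable manifolds, while its reduced form holds for homology spheres with no smooth factor. Explicit non-reduced character schemes appear in \cite{HP} and, at abelian characters of small Seifert manifolds, in \cite{Det}. The fact that character schemes of closed oriented 3-manifolds are locally critical loci of algebraic functions is known over algebraically closed fields, by \cite{PTVV,BBJ}. Part (2) of Theorem \ref{main} is a real version which concerns the Chern-Simons function itself. The main content of the theorem lies in the existence statements of Parts (1) and (3).

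The idea of Part (1) is as follows. A function $f$ is determined up to coordinates by its class modulo $J^2$, where $J$ is its Jacobian ideal. For the Chern-Simons function this class is a bordism invariant (Section \ref{families}). We use algebraic $K$-theory to realize the class on some closed 3-manifold (Section \ref{tori}), and then use surgery to reach a homology sphere with the correct Zariski tangent space (Section \ref{groups}).

\section{The Chern-Simons function on a family of representations}\label{families}

Fix $p\in\RR^n$. Let $\Lambda$ be the ring of formal real power series in $x-p$, with maximal ideal $\fm$. A system $Q(x,y)=0$ of $m$ polynomial equations with integer coefficients, where $y\in\RR^m$, is {\em regular at $(p,q)$} if $Q(p,q)=0$ and $\partial Q/\partial y$ is invertible there. It then has a unique analytic solution $y(x)$ with $y(p)=q$. Let $\cO\subset\Lambda$ be the set of components of all such solutions. This is the ring of algebraic power series over $\QQ$ at $p$.

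We use the following standard facts. The ring $\cO$ is a filtered union of local rings of \'etale $\QQ[x]$-algebras. Hence it is a regular local ring, $\Omega^1_{\cO/\QQ}$ is free on the $dx_j$, the ring $\Lambda$ is faithfully flat over $\cO$, and $\fp\Lambda$ is radical for every prime $\fp\subset\cO$. The implicit function theorem holds in $\cO$. In particular, $\cO$ contains the real algebraic numbers, and the positive roots of each $a\in\cO$ with $a(p)>0$.

For a commutative ring $R$, let $G(R)$ be the group of quaternions of norm one with coefficients in $R$. Let $I\subset\fm$ be an ideal. A {\em family} on a manifold $X$ is a homomorphism $\tilde\rho\colon\pi_1(X)\to G(\Lambda/I)$. We write $\rho$ for its value at $p$. If $I\subset\fm^2$, the family has a derivative $D\tilde\rho\colon\RR^n\to H^1(X;\fg_\rho)$.

Modulo any power of $\fm$, the group $G(\Lambda/I)$ is a Lie group, an extension of $G$ by a simply connected nilpotent group. Its principal bundles are therefore trivial over 3-manifolds and over connected 4-manifolds with nonempty boundary. Over a 3-manifold, any trivialization on the boundary extends. So if $X$ is such a manifold, $\tilde\rho$ is the holonomy of a flat connection with coefficients in $\Lambda/I$. Lifting the coefficients to $\Lambda$ gives a power series $A$ of connections with $F_A\equiv0$ modulo $I$. We say that $A$ {\em represents} $\tilde\rho$. When $X=M$ is a closed oriented 3-manifold, set
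$$\cs(\tilde\rho)=\CS(A)-\CS(A)(p)\in\fm/I^2 .$$
Functions modulo $I^2$ play the same role in Joyce's d-critical loci \cite{Joyce}.

\begin{lemma}\label{cs}
The class $\cs(\tilde\rho)$ does not depend on $A$, and is invariant under oriented cobordisms over which $\tilde\rho$ extends. If $\rho$ is irreducible and $I\subset\fm^2$, there is a formal map $\psi\in H^1(M;\fg_\rho)\otimes\fm$, with linear part $\pm D\tilde\rho$, such that $\cs(\tilde\rho)=S_\rho\circ\psi$ modulo $I^2$.
\end{lemma}

\begin{proof}
Two choices of $A$ differ by a gauge transformation, which changes $\CS$ by a constant, and by a form $a$ with coefficients in $I$. Adding $a$ changes $\CS$ by $\int\langle F_A\wedge a\rangle$ plus terms of higher order in $a$, and all of these lie in $I^2$. If $A$ represents a family on a cobordism $W$, the values of $\CS$ on the two ends differ by $\frac12\int_W\langle F_A\wedge F_A\rangle\in I^2$.

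For the last statement, put the flat connection over $\Lambda/I$ in Coulomb gauge, order by order. It becomes $A_0+\psi+b$, and flatness forces $b=b(\psi)$. Lift $\psi$ to $\Lambda$. Then $A_0+\psi+b(\psi)$ represents $\tilde\rho$.
\end{proof}

The proof of the first statement uses only Stokes' theorem, so piecewise smooth connections may also be used to compute $\cs$. The next lemma is due to Tougeron \cite{Tou}.

\begin{lemma}\label{tougeron}
Let $f\in\fm^3$ and let $J$ be the ideal generated by the $f_j=\partial f/\partial x_j$. If $g-f\in J^2$, then $g$ and $f$ differ by a formal change of coordinates.
\end{lemma}

\begin{proof}
Write $g-f=\sum h_{ij}f_if_j$ and $f(x+\xi)=f+\sum f_i\xi_i+\sum q_{kl}(x,\xi)\xi_k\xi_l$, where $q_{kl}(p,0)=0$. Put $\xi_i=\sum_j y_{ij}f_j\in\fm^2$. Then $f(x+\xi)=g$ provided that $y_{ij}+\sum q_{kl}\,y_{ki}y_{lj}=h_{ij}$. At $x=p$ this system reads $y=h(p)$, so the implicit function theorem solves it.
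\end{proof}

By Artin approximation \cite{Artin}, convergent series which differ by a formal change of coordinates also differ by an analytic one. We will compute $\cs$ through its differential, using the following lemma.

\begin{lemma}\label{integrate}
For every proper ideal $I\subset\cO$ there is an integer $N\ge1$ with the following property. Suppose that $g\in\fm$ and $dg\equiv\alpha$ modulo $I^N\Lambda$, where $\alpha$ is a 1-form with coefficients in $I$. Then $g\in\cO+I^2\Lambda$. If $\alpha=0$, then $g\in I^2\Lambda$.
\end{lemma}

\begin{proof}
Take a primary decomposition of $I^2$. Choose $N$ so that $\fp^N\subset\fq$ for each primary component $\fq$ with radical $\fp$. Fix such a pair and put $\Lambda_\fp=\Lambda\otimes_\cO\cO_\fp$. A series in $\fm$ lies in the radical of its Jacobian ideal \cite[\S7.1]{HS}, so $g\in\fp\Lambda$.

Let $y_1,\dots,y_c$ be a regular system of parameters of $\cO_\fp$. Their differentials are independent at $\fp$, so there are derivations $D_k$ of $\cO_\fp$ with $D_ky_l=\delta_{kl}$. These are combinations of the $\partial/\partial x_j$, and hence act on $\Lambda_\fp$. Put $D=\sum y_kD_k$. Then $D-m$ maps $\fp^m\Lambda_\fp$ into $\fp^{m+1}\Lambda_\fp$, so $\prod_{m=1}^{N-1}(1-D/m)$ annihilates $g$ modulo $\fp^N\Lambda_\fp$. Writing this operator as $1-r(D)D$ with $r\in\QQ[t]$, we get
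$$g\equiv r(D)Dg\equiv r(D)\,\alpha(D)\pmod{\fp^N\Lambda_\fp},$$
and the right side lies in $\cO_\fp$.

Now $B=\cO/I^2$ embeds in $B'=\prod\cO_\fp/\fq\cO_\fp$. We have shown that the image of $g$ in $B'\otimes\Lambda$ lies in $B'$, and is zero if $\alpha=0$. By faithful flatness, $B\otimes\Lambda$ embeds in $B'\otimes\Lambda$ and meets $B'$ in $B$.
\end{proof}

\section{Tori which bound over $SU(2)$}\label{tori}

Two commuting elements $u,v$ of a discrete group $\Gamma$ determine a map from the 2-torus to $B\Gamma$, and so a class $u\wedge v\in H_2(\Gamma;\ZZ)$. This section gives a criterion for a sum of such classes to vanish when $\Gamma=G(\cO/I)$.

The first step concerns Steinberg symbols. For Artinian rings, and for split nilpotent extensions, it is a form of Bloch's theorem \cite{Bloch} (see also \cite{GT}). We need it without these hypotheses, and deduce it from the work of Corti\~nas, Haesemeyer and Weibel. In this section differentials and cyclic homology are taken over $\QQ$.

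\begin{proposition}\label{K2}
Let $R$ be a commutative local $\overline\QQ$-algebra, let $a_1,\dots,a_n\in R$ be nilpotent, and let $v_1,\dots,v_n\in R^\times$. If $\sum a_j\dlog v_j$ is exact in $\Omega^1_R$, then $\sum\{e^{a_j},v_j\}=0$ in $K_2(R)$.
\end{proposition}

\begin{proof}
Both $K_2$ and $\Omega^1$ commute with filtered unions. So we may replace $R$ by a local subring which is essentially of finite type over $\QQ$ and in which the hypothesis holds. The algebraic closure $k$ of $\QQ$ in its residue field is a number field. After adjoining $k$ and localizing, we may assume that $k\subset R$.

For a presheaf of spectra $E$ on schemes essentially of finite type over $\QQ$, let $\cF_E$ be the homotopy fiber of the map from $E$ to its cdh-fibrant replacement. We use three results from \cite{CHW}.
\begin{itemize}
\item The Chern character gives a natural isomorphism $\pi_2\cF_K\cong\pi_2\cF_{HN}\cong\pi_1\cF_{HC}$ (Theorem 1.6).
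\item The Hodge decomposition of $HC$ passes to the replacement, and the weight one part of $\pi_2$ of the replacement is $\mathbb H^0_{cdh}(-,\Omega^0\to\Omega^1)$ (Proposition 2.1 and Theorem 2.2).
\item On smooth schemes, $K$, $HC$ and $\Omega^i$ agree with their cdh versions (Example 1.3, Theorem 2.4 and Corollary 2.5).
\end{itemize}

Consider first $R_0=\QQ[a,v^{\pm1}]/(a^m)$, a split nilpotent extension of the smooth ring $\QQ[v^{\pm1}]$. Here $\pi_2\cF_K(R_0)$ is the kernel of $K_2(R_0)\to K_2(\QQ[v^{\pm1}])$, and $\pi_1\cF_{HC}(R_0)$ is the part of $HC_1(R_0)=\Omega^1_{R_0}/dR_0$ of positive degree in $a$. The latter has weight one. Let $\gamma$ be the element corresponding to $\{e^a,v\}$. The Chern character lifts the Dennis trace, and Connes' operator induces $d$. Hence $d\gamma=c\,da\wedge\dlog v$ for a universal constant $c$. Euler's formula shows that $d$ is injective on the part of positive degree, so $\gamma=c\,a\dlog v$.

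Push this forward along the maps $R_0\to R$ given by the pairs $(a_j,v_j)$, and add. We find that $\sum\{e^{a_j},v_j\}$ is the image of an element $\xi\in\pi_2\cF_K(R)\cong\pi_1\cF_{HC}(R)$ which has weight one and maps to zero in $HC_1(R)$. With $X=\Spec R$, there is an exact sequence
$$HC^{(1)}_2(R)\to\mathbb H^0_{cdh}(X,\Omega^0\to\Omega^1)\to\pi_1\cF_{HC}^{(1)}(R)\to HC_1^{(1)}(R).$$
It suffices to show that the first map is onto. Its image contains the constants $k=HC_2^{(1)}(k)$.

Let $s$ be a cdh function on $X$ with $ds=0$. Its value at the closed point is algebraic over $\QQ$, so after subtracting an element of $k$ we may assume that this value is zero. By resolution of singularities and Noetherian induction, $X$ has a proper cdh cover by regular schemes. On each connected component of the cover, $s$ is a regular function which is algebraic over $\QQ$, and so is either zero or a unit. By properness the component meets the closed fiber, where $s$ vanishes. Hence $s=0$.
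\end{proof}

The second step passes from $K_2$ to the homology of $G$. For the real numbers, results of this kind go back to Alperin and Dennis \cite{AD} and Sah \cite{Sah}. We give a direct argument for our rings.

\begin{proposition}\label{descent}
Let $R=\cO/I$ with $I$ a proper ideal, and let $u_j,v_j\in R[\bbi]$ have norm one. If $\sum\{u_j,v_j\}=0$ in $K_2(R[\bbi])$, then $\sum u_j\wedge v_j=0$ in $H_2(G(R);\ZZ)$.
\end{proposition}

\begin{proof}
For commuting invertible quaternions $g,h$ over $R$, write $g\wedge h$ for $(g/|g|)\wedge(h/|h|)$. This is invariant under conjugation, and is bimultiplicative and alternating on $R[\bbi]^\times$. That group is divisible, so changing the sign of an argument has no effect. Let $R_+$ be the uniquely divisible group of elements $a\in R$ with $a(p)>0$. Below, all inequalities, all references to closeness and all non-degeneracy conditions refer to values at $p$.

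Suppose $a,b,c\in R_+$ satisfy the strict triangle inequalities. There is a quaternion $z$ with $|z|=a/c$ and $|1-z|=b/c$. It is unique up to conjugation in $G(R)$, and can be taken in $R[\bbi]$. Put
$$\delta(a,b,c)=z\wedge(1-z).$$
If $g,h$ and $d=\pm g\pm h$ form a non-degenerate triangle, then $\delta(|g|,|h|,|d|)=(d^{-1}g)\wedge(d^{-1}h)$. For $g,h\in R[\bbi]$ this equals $g\wedge h+h\wedge d+d\wedge g$. Hence $\delta$ is invariant under scaling and changes sign under transpositions. It vanishes on isosceles triangles, since $z\wedge\bar z=0$.

\smallskip
{\em Step 1: a five-term relation.} Let $0,1,g,h$ be quaternions spanning a non-degenerate tetrahedron. Put $g'=1-g$, $h'=1-h$ and
$$d=g-h=h'-g'=h'g-hg' .$$
We claim that
\begin{equation}\label{five}
\delta(|hg'|,|h'g|,|d|)=\delta(|g'|,|h'|,|d|)+\delta(|h|,|h'|,1)+\delta(|g'|,|g|,1)+\delta(|h|,|g|,|d|).
\end{equation}
(The first triangle is non-degenerate by Ptolemy's inequality.) Write $G(R)=F/K$ with $F$ free. By Hopf's formula, $u\wedge v$ is the commutator of lifts of $u$ and $v$ to the central extension $F/[F,K]$. Normalize $g,g',h,h',d$ and lift them, keeping the same names. If $d^{-1}u$ and $d^{-1}v$ commute in $G(R)$, then $ud^{-1}v$ and $vd^{-1}u$ differ by the central element $(d^{-1}u)\wedge(d^{-1}v)$. Now rewrite
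$$hg'd^{-1}h'g\ \leadsto\ hh'd^{-1}g'g\ \leadsto\ h'hd^{-1}gg'\ \leadsto\ h'gd^{-1}hg' .$$
The central factors that appear are the four terms on the right of \eqref{five}, and the ratio of the first word to the last is the term on the left.

\smallskip
{\em Step 2: $\delta$ is bimultiplicative.} Let $(a,b,c)$ be a triangle, let $r\in R_+$ exceed its circumradius, and let $\lambda\in R_+$ be close to $1$. There is a non-degenerate tetrahedron with this base whose apex is at distance $r$ from the two ends of the side $c$ and at distance $\lambda r$ from the third vertex. Its coordinates are found by taking square roots in $R_+$. After scaling, \eqref{five} gives
$$\delta(a,b,\lambda c)-\delta(a,b,c)=\delta(a/r,1,\lambda)-\delta(b/r,1,\lambda).$$
In terms of the antisymmetric function $D(a,b)=\delta(a,b,1)$, this says that
\begin{equation}\label{step}
D(\lambda a,b)-D(a,b)=D(\lambda,b/r)-D(\lambda,1/r)
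\end{equation}
whenever $r$ exceeds the circumradius of $(a,b,1)$ and $\lambda$ is close to $1$. The closeness required is locally uniform in the real numbers $a(p),b(p),r(p)$.

Taking $r=1$ shows that $D$ is bimultiplicative for arguments close to $1$. Therefore $\beta(a,b)=m^2D(a^{1/m},b^{1/m})$ is independent of $m$ for $m$ large. It is antisymmetric and bimultiplicative on all of $R_+$, and agrees with $D$ near $(1,1)$.

Next take $a=1$, $b=\mu$ close to $1$, and $r=1/t$ with $t\le1$. Then \eqref{step} reads $D(\lambda,\mu t)-D(\lambda,t)=\beta(\lambda,\mu)$. Summing along the powers of a high root of $t$ gives $D(\lambda,t)=\beta(\lambda,t)$ for $\varepsilon\le t\le1$, provided $\lambda$ is close to $1$ in terms of $\varepsilon$.

Finally, take $r$ large in \eqref{step}. The right side becomes $\beta(\lambda,b)$. So $D-\beta$ is unchanged when either argument is multiplied by an element close to $1$, locally uniformly on the set of triangles. If $(a,b,1)$ is a triangle, so is $(a^s,b^s,1)$ for $0\le s\le1$. Moving along this path in small rational steps shows that $D=\beta$.

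\smallskip
{\em Step 3: a Steinberg symbol.} For $z,w\in R[\bbi]^\times$ put $\sigma(z,w)=z\wedge w-\beta(|z|,|w|)$. This is bimultiplicative and antisymmetric. By Step 2, $\sigma(z,1-z)=0$ whenever $z(p)$ is not real. Suppose that $z(p)$ is real and different from $0$ and $1$. Put $g=z$ and $h=\bbi$, and define $g',h',d$ as in Step 1. Expanding shows that
$$\sigma(hg'/d,h'g/d)=\sigma(g'/d,h'/d)+\sigma(h,h')+\sigma(g',g)+\sigma(h/d,g/d).$$
Every term other than $\sigma(g',g)$ comes from a non-degenerate triangle, and so vanishes. Hence $\sigma(z,1-z)=0$ whenever $z$ and $1-z$ are units.

For a local ring with infinite residue field, these relations and bimultiplicativity present $K_2$ \cite{vdK,NS}. So $\sigma$ defines a homomorphism $K_2(R[\bbi])\to H_2(G(R);\ZZ)$, and it sends $\{u_j,v_j\}$ to $u_j\wedge v_j$.
\end{proof}

\section{Perfect groups and surgery to a homology sphere}\label{groups}

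We first encode polynomial equations in the representations of a perfect group. The use of orthogonality between rotation axes to carry out von Staudt's arithmetic follows Kapovich and Millson \cite{KM}.

Call a finite system of equations in $\tau\in\RR^m$ {\em elementary} if each equation has the form $r=s+t$ or $r=st$, where $r,s,t$ are coordinates of $\tau$ or the constants $0,1$. Any polynomial system over $\ZZ$ becomes elementary on introducing new variables which are polynomials in the old ones. Write $[a:b:c]$ for the unit quaternion in the direction of $a\bbi+b\bbj+c\bbk$. Let $\Phi\subset G$ be the binary octahedral group. Conjugation by $\Phi$ and inversion together realize all signed permutations of $a,b,c$.

\begin{proposition}\label{staudt}
Let $Z$ be the set of real solutions of an elementary system, and let $C\subset Z$ be compact. There are a finitely presented perfect group $\Delta$ and irreducible representations $\rho_\tau\colon\Delta\to G$, defined for $\tau$ in an open neighborhood $U$ of $C$ in $Z$, with the following properties.
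\begin{enumerate}
\item[(a)] The map $\tau\mapsto[\rho_\tau]$ is a homeomorphism from $U$ onto an open subset of $\chi^*(\Delta)$. Its derivative identifies the solution space of the linearized system with $H^1(\Delta;\fg_{\rho_\tau})$.
\item[(b)] The entries of $\rho_\tau$ are obtained from $\tau$ and real algebraic constants by arithmetic operations and square roots of positive quantities. The image contains $\Phi$ and all the elements $[s:t:1]$, where $s,t$ are coordinates of $\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
The generators of $\Delta$ are the elements of $\Phi$, and elements $e_{s,t}$ and $q_{s,t}$ for each ordered pair $s,t$ of coordinates or constants $0,1$. The intended value of $e_{s,t}$ is $[s:t:1]$. Accordingly, a symbol such as $[1:0:-s]$ will denote a $\Phi$-conjugate of $e_{s,0}^{\pm1}$ with that intended value. A unit quaternion $e$ is pure exactly when $e^2=-1$, and two pure ones are orthogonal exactly when $(ee')^2=-1$. We abbreviate the latter relation as $e\perp e'$, where $-1$ is the element of $\Phi$.

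Choose $l$ so large that, for $\tau\in C$, each $[s:t:1]$ makes an angle less than $2\theta$ with $\bbi$, where $\theta=\pi l/(2l+1)$. Impose the multiplication table of $\Phi$ and the following relations:
\begin{enumerate}
\item[(i)] $e_{s,t}^2=q_{s,t}^2=-1$, \ $e_{0,0}=\bbk$, \ $e_{1,0}=(\bbi+\bbk)/\sqrt2$, \ and \ $e_{s,0}\perp\bbj$;
\item[(ii)] $e_{s,t}\perp[1:0:-s]$ and $e_{s,t}\perp[0:1:-t]$;
\item[(iii)] $e_{s,t}\perp[1:1:-r]$ for each equation $r=s+t$, and $[s:1:r]\perp[t:0:-1]$ for each equation $r=st$;
\item[(iv)] $(q_{s,t}e_{s,t})^{2l+1}=(q_{s,t}\bbi)^{2l+1}=(-1)^{l+1}$.
\end{enumerate}
Let $\rho_\tau$ be the identity on $\Phi$ and send $e_{s,t}$ to $[s:t:1]$. Let it send $q_{s,t}$ to the unit vector $q$ which makes the angle $\theta$ with both $[s:t:1]$ and $\bbi$, and for which $([s:t:1],\bbi,q)$ is a positive basis. The relations hold, and so does (b).

The representation of the finite group $\Phi$ is rigid and has centralizer $\pm1$. So a representation near $\rho_\tau$ is conjugate to a unique nearby one which is the identity on $\Phi$. For such a representation, (i) gives $e_{s,0}=[s':0:1]$ for a unique $s'$ near $s$, and (ii) gives $e_{s,t}=[s':t':1]$. Then (iii) says exactly that $\tau'$ solves the system. Relation (iv) fixes the angles that $q_{s,t}$ makes with $e_{s,t}$ and $\bbi$, and these two conditions are transverse. Hence the representation is $\rho_{\tau'}$. The same argument applies over $\RR[\varepsilon]/(\varepsilon^2)$, since $H^0(\Phi;\fg)=H^1(\Phi;\fg)=0$. Distinct values of $\tau$ give non-conjugate representations, because a conjugating element centralizes $\Phi$. This proves (a).

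The elements $-1$ and $\bbi$ lie in $[\Phi,\Phi]$, so they vanish in $H_1(\Delta)$. By (i) and (iv), so do all the $q_{s,t}$ and $e_{s,t}$. Since $e_{1,0}$ generates $H_1(\Phi)=\ZZ/2$, the group $\Delta$ is perfect.
\end{proof}

\begin{corollary}\label{subgroup}
Let $I\subset\cO$ be an ideal contained in $\fm^2$. Every finite subset of $G(\cO/I)$ lies in a finitely generated perfect subgroup $\Delta$ such that the value $\rho$ at $p$ of the inclusion is irreducible, and its derivative $\RR^n\to H^1(\Delta;\fg_\rho)$ is an isomorphism.
\end{corollary}

\begin{proof}
Lift the given elements to $G(\cO)$. Each $h\in G(\cO)$ is a product of pure elements. Indeed, if $h(p)\neq\pm1$ there is a pure $e\in G(\cO)$ orthogonal to the imaginary part of $h$, and then $he$ is pure. If $h(p)=\pm1$, apply this to $h\bbi$. Each pure element is a $\Phi$-conjugate of some $[s:t:1]^{\pm1}$ with $s,t\in\cO$.

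Choose a regular system whose solution has all of these $s,t$ among its components, and make it elementary. Its solutions near the given point, and its linearized solutions there, are parametrized by $x\in\RR^n$. Proposition \ref{staudt} gives a perfect group $\Delta'$ and a homomorphism $\Delta'\to G(\cO)$ whose image contains the lifts, and whose derivative $\RR^n\to H^1(\Delta';\fg_\rho)$ is an isomorphism. Let $\Delta$ be its image in $G(\cO/I)$. The isomorphism factors through the injection $H^1(\Delta;\fg_\rho)\to H^1(\Delta';\fg_\rho)$, which is therefore bijective.
\end{proof}

The next proposition makes the ordinary intersection form of a surgery unimodular while making a twisted form definite.

\begin{proposition}\label{surgery}
Let $Y$ be a closed connected oriented 3-manifold, $\varphi\colon\pi_1(Y)\to\Delta$ a surjection onto a perfect group, and $r_1,\dots,r_s\in\ker\varphi$. Let $C$ be a compact set of irreducible representations of $\Delta$. Suppose either that $X=Y\times[0,1]$ and $C$ is a point, or that $X$ is a 4-dimensional 1-handlebody with boundary $Y$. Then there is a framed link $L\subset Y$ with the following properties, where $W$ is obtained from $X$ by attaching 2-handles along $L$.
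\begin{enumerate}
\item[(a)] The components of $L$ represent elements of $\ker\varphi$, among them $r_1,\dots,r_s$.
\item[(b)] Surgery on $L$ yields a homology sphere.
\item[(c)] For $\rho\in C$, every $\xi\in H_2(W;\fg_\rho)$ with nonzero image in $H_2(W,X;\fg_\rho)$ satisfies $\xi\cdot\xi>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Present $Y$ as integral surgery on a link $L_0\subset S^3$ with linking matrix $B$. Since $\Delta$ is perfect, $\ker\varphi$ maps onto $H_1(Y)$. For each component of $L_0$, choose a curve in $\ker\varphi$ which is homologous to its meridian. After sliding these curves over $L_0$, we may assume that their matrix of linking numbers with $L_0$ is the identity. Add curves representing $r_1,\dots,r_s$, and call the result $L=L_1\cup\dots\cup L_l$. By changing crossings of $L$ and choosing framings, arrange that $L_0\cup L$ has linking matrix
$$\begin{pmatrix}B&I&*\\ I&0&0\\ *&0&I\end{pmatrix}.$$
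This is unimodular, so (a) and (b) hold.

Write $m=(m_1,\dots,m_l)$ for the image of $\xi$ in $H_2(W,X;\fg_\rho)=\fg^l$. There is a constant $c$ such that $|\xi\cdot\xi|\le c|m|^2$ for all $\xi$ and all $\rho\in C$. When $X=Y\times[0,1]$, this holds because classes from $Y$ lie in the radical of the intersection form. When $X$ is a 1-handlebody, it holds because the form is given on cellular 2-cycles by a fixed matrix over $\ZZ[\pi_1(W)]$, and $\ad\rho$ is orthogonal.

We now change $L$ as in Wall's realization theorem \cite[Theorem 5.8]{Wall}. Given $g\in\pi_1(Y)$, push a finger out of $L_j$ along $g$ and clasp it with $L_j$, so that the trace of this regular homotopy has one negative double point. Carry the framing along, and then increase it by $2$. The new 4-manifold is homotopy equivalent to $W$ relative to $X$, and corresponding cycles differ by inserting the trace of the homotopy. The framing and the double point therefore change $\xi\cdot\xi$ by
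$$2|m_j|^2-2\langle m_j,\ad\rho(g)\,m_j\rangle=|m_j-\ad\rho(g)\,m_j|^2 .$$
The same count with trivial coefficients shows that the linking matrix does not change. So (a) and (b) persist.

Perform this move $t$ times for each $j$ and each $g$ in a finite generating set. By irreducibility and compactness, there is $\varepsilon>0$ such that $\sum_g|v-\ad\rho(g)v|^2\ge\varepsilon|v|^2$ for all $v\in\fg$ and $\rho\in C$. Then (c) holds once $t>c/\varepsilon$.
\end{proof}

\begin{proposition}\label{hyp}
For every closed connected oriented 3-manifold $M$ there are a cobordism from $M$ to a hyperbolic manifold $M'$, and a retraction of its fundamental group onto $\pi_1(M)$, with the following properties. The induced map $\pi_1(M')\to\pi_1(M)$ gives isomorphisms on $H_1(-;\ZZ)$ and on $H^1(-;\fg_\rho)$ for every $\rho$, and it embeds $\chi^*(M)$ as an open and closed subset of $\chi^*(M')$.
\end{proposition}

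\begin{proof}
By the main theorem of \cite{AKMR}, $M$ is invertibly $\ZZ[\pi_1(M)]$-homology cobordant to a hyperbolic manifold $M'$. This provides the retraction. It also shows that the cover of $M'$ induced from the universal cover of $M$ is connected and has $H_1=0$. So $\pi_1(M')\to\pi_1(M)$ is onto with perfect kernel $K$. The two isomorphisms follow, and $\chi^*(M)$ is closed in $\chi^*(M')$.

If it were not open, the curve selection lemma would give an analytic arc $\rho_t$ of representations with $\rho_0$ trivial on $K$ and $\rho_t$ nontrivial on $K$ for $t>0$. Its Taylor series would map $K$ nontrivially to the kernel of $G(\RR[[t]])\to G$. This is impossible, since that kernel is residually nilpotent.
\end{proof}

\section{Proof of Part (1)}

If the Hessian of $P$ at $p$ has rank $r$, it has an invertible principal $r\times r$ submatrix. Solve for the corresponding $r$ variables by setting their partial derivatives equal to zero, and substitute. By the splitting lemma, $P$ is stably equivalent to the resulting function $f$ of the remaining variables. Renaming these $x_1,\dots,x_n$ and their base point $p$, we have $f\in\cO$ and $f-f(p)\in\fm^3$. Let $J\subset\cO$ be the ideal generated by the partial derivatives of $f$, so that $J\subset\fm^2$.

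We first construct a closed 3-manifold carrying a family with $\cs=f-f(p)$. Let $N$ be the integer given by Lemma \ref{integrate} for $J$, and let $R=\cO/J^N$. Put
$$a_j=\tfrac12(1+x_j^2)\frac{\partial f}{\partial x_j},\qquad b_j=2\arctan x_j,\qquad\text{so that}\qquad\sum a_j\,db_j=df .$$
The elements
$$u_j=e^{a_j\bbi},\qquad v_j=e^{b_j\bbi}=\frac{1+x_j\bbi}{1-x_j\bbi}$$
lie in $R[\bbi]$, because $a_j$ is nilpotent in $R$, and they have norm one. The ring $R[\bbi]$ is a local $\overline\QQ$-algebra, and $\sum a_j\bbi\dlog v_j=-df$ is exact. Propositions \ref{K2} and \ref{descent} give $\sum u_j\wedge v_j=0$ in $H_2(G(R);\ZZ)$.

Homology and oriented bordism agree in dimension two. So there is a compact connected oriented 3-manifold $E$, bounded by $n$ tori with oriented bases $\mu_j,\lambda_j$, and a homomorphism $\pi_1(E)\to G(R)$ taking $(\mu_j,\lambda_j)$ to a conjugate of $(u_j,v_j)$. Let $Y$ be the Dehn filling of $E$ along the $\mu_j$. Since $u_j\equiv1$ modulo $J$, we obtain a family $\tilde\rho\colon\pi_1(Y)\to G(\cO/J)$.

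We compute $\cs(\tilde\rho)$ by the method of Kirk and Klassen \cite{KK}. On $E$, choose $A$ to be flat modulo $J^N$ and equal to $-(a_j\,d\theta+b_j\,d\phi)\bbi$ near the $j$-th torus, where $\theta,\phi\in\RR/\ZZ$ are coordinates along $\mu_j,\lambda_j$. Extend it over the solid torus as $-(\kappa(r)a_j\,d\theta+b_j\,d\phi)\bbi$, where $\kappa$ is $0$ near the core and $1$ near the boundary. Then $A$ represents $\tilde\rho$. In the formula
$$\frac{\partial\CS(A)}{\partial x_k}=\int_Y\Big\langle F_A\wedge\frac{\partial A}{\partial x_k}\Big\rangle,$$
the contribution of $E$ lies in $J^N\Lambda$. The $j$-th solid torus contributes $\pm a_j\,\partial b_j/\partial x_k$, with a sign independent of $j$. Orienting $Y$ suitably, we get $d\CS(A)\equiv df$ modulo $J^N\Lambda$. By Lemma \ref{integrate},
\begin{equation}\label{value}
\cs(\tilde\rho)=f-f(p)\pmod{J^2\Lambda}.
\end{equation}

Next we pass to a homology sphere. By Corollary \ref{subgroup}, the image of $\tilde\rho$ lies in a finitely generated perfect group $\Delta\subset G(\cO/J)$ for which $\rho$ is irreducible and $\RR^n\to H^1(\Delta;\fg_\rho)$ is an isomorphism. After taking connected sums with copies of $S^1\times S^2$, we may assume that $\tilde\rho$ maps $\pi_1(Y)$ onto $\Delta$. This is a cobordism, so \eqref{value} still holds.

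The subspace $H^1(\Delta;\fg_\rho)\subset H^1(Y;\fg_\rho)$ consists of the classes which vanish on $\ker\tilde\rho$. By finite dimensionality, it is cut out by vanishing on finitely many elements $r_1,\dots,r_s\in\ker\tilde\rho$. Apply Proposition \ref{surgery} with $X=Y\times[0,1]$ and $C=\{\rho\}$. We obtain a cobordism $W$ from $Y$ to a homology sphere $M$ over which $\tilde\rho$ extends, and $H^1(W;\fg_\rho)=H^1(\Delta;\fg_\rho)$.

The restriction $H^1(W;\fg_\rho)\to H^1(M;\fg_\rho)$ is injective, because $\pi_1(M)\to\pi_1(W)$ is onto. The next map in the sequence of the pair, $H^1(M;\fg_\rho)\to H^2(W,M;\fg_\rho)$, is Poincar\'e dual to
$$H_2(M;\fg_\rho)\to H_2(W;\fg_\rho)\to H_2(W,Y;\fg_\rho).$$
Classes from the boundary have self-intersection zero, so this composite vanishes by Proposition \ref{surgery}(c). Thus the family on $M$ satisfies \eqref{value}, and its derivative $\RR^n\to H^1(M;\fg_\rho)$ is an isomorphism. By Proposition \ref{hyp} and Lemma \ref{cs}, both properties persist when $M$ is replaced by a hyperbolic homology sphere.

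Lemma \ref{cs} now gives an invertible formal map $\psi$ with $S_\rho\circ\psi\equiv f-f(p)$ modulo $J^2\Lambda$. By Lemma \ref{tougeron} and Artin approximation, $S_\rho$ and $f-f(p)$ differ by an analytic change of coordinates. \qed

\section{Proof of Part (2)}

Choose $g_1,g_2\in\pi_1(M)$ whose images under $\rho$ do not commute, and conjugate $\rho$ so that $\rho(g_1)\in\operatorname{span}(1,\bbi)$ and $\rho(g_2)\in\operatorname{span}(1,\bbi,\bbj)$. These linear conditions define a local slice for conjugation. So the germ of the character scheme at $[\rho]$ is the germ, at a real point, of a system of equations over $\ZZ$. Use the implicit function theorem to eliminate variables until $n=\dim H^1(M;\fg_\rho)$ remain. The remaining equations generate an ideal $I\subset\cO$ contained in $\fm^2$, and there is a tautological family $\tilde\rho\colon\pi_1(M)\to G(\cO/I)$.

The map $\psi$ of Lemma \ref{cs} is invertible, and it induces the identification of this germ with the critical locus of $S_\rho$. Hence $g=S_\rho\circ\psi\in\fm^3$ has Jacobian ideal $I\Lambda$, and $g\equiv\cs(\tilde\rho)$ modulo $I^2\Lambda$. We claim that $\cs(\tilde\rho)$ is represented by an element of $\cO$.

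Let $N$ be given by Lemma \ref{integrate}, and put $R=\cO/I^{N+1}$. Triangulate $M$. The flat bundle of $\tilde\rho$ is described by constant transition functions $\bar h_{\sigma\tau}\in G(\cO/I)$, one for each face $\tau$ of each simplex $\sigma$. We lift these to maps $h_{\sigma\tau}\colon\tau\to G(R)$ which are polynomial in barycentric coordinates and satisfy the cocycle condition. This is done by induction on $\dim\sigma$ and then on $\dim\tau$. The cocycle condition prescribes $h_{\sigma\tau}$ on $\partial\tau$. There it is a constant times $\exp\xi$, where $\xi$ is piecewise polynomial with values in $\fg\otimes I/I^{N+1}$. Piecewise polynomial forms on the boundary of a simplex extend to polynomial forms on the simplex \cite[\S7]{Sul}, so $\xi$ extends over $\tau$. In the same way we construct polynomial 1-forms $A_\sigma$ with values in $\fg\otimes I/I^{N+1}$ which are compatible under the $h_{\sigma\tau}$.

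Trivialize the resulting bundle over $\Lambda/I^{N+1}\Lambda$ by maps $t_\sigma$ with $t_\sigma|_\tau=h_{\sigma\tau}t_\tau$. The connection $A$ given on $\sigma$ by $t_\sigma^{-1}A_\sigma t_\sigma+t_\sigma^{-1}dt_\sigma$, with its coefficients lifted to $\Lambda$, represents $\tilde\rho$. Write $\partial_k=\partial/\partial x_k$ and $\eta_\sigma=(\partial_kt_\sigma)t_\sigma^{-1}$. Then
$$\partial_kA=t_\sigma^{-1}(\partial_kA_\sigma+d_{A_\sigma}\eta_\sigma)t_\sigma,\qquad\eta_\sigma|_\tau=(\partial_kh_{\sigma\tau})h_{\sigma\tau}^{-1}+h_{\sigma\tau}\eta_\tau h_{\sigma\tau}^{-1}.$$
Apply Stokes' theorem and the Bianchi identity on each 3-simplex. The terms involving $\eta_\tau$ cancel in pairs, leaving
$$\partial_k\CS(A)\equiv\sum_{\dim\sigma=3}\Big(\int_\sigma\langle F_{A_\sigma}\wedge\partial_kA_\sigma\rangle+\sum_{\tau\subset\partial\sigma}\int_\tau\langle F_{A_\sigma},(\partial_kh_{\sigma\tau})h_{\sigma\tau}^{-1}\rangle\Big)\pmod{I^N\Lambda}.$$
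Each integrand is a polynomial form with coefficients in $I/I^N$, and monomials have rational integrals. So the right side lies in $I/I^N$, and Lemma \ref{integrate} proves the claim.

Thus there is $f\in\cO$ with $f-g\in I^2\Lambda$. By Lemma \ref{tougeron} and Artin approximation, $S_\rho$ and $f$ differ by an analytic change of coordinates. Write $f=y_1(x)$, where $y(x)$ solves a regular system $Q(x,y)=0$, and put
$$P(x,y,\lambda)=y_1+\sum_i\lambda_iQ_i(x,y).$$
Near $(p,y(p))$, the equations $\partial P/\partial\lambda=\partial P/\partial y=0$ have a unique solution $(y(x),\lambda(x))$. The Hessian in $(y,\lambda)$ is non-degenerate there, and $P$ takes the value $f(x)$. By the splitting lemma, the germ of $P$ at $(p,y(p),\lambda(p))$ is stably equivalent to $f$. \qed

\section{Proof of Part (3)}

Let $V$ be a compact union of components of a real algebraic set. Every real algebraic set is homeomorphic to one defined over the real algebraic numbers \cite{PR}. Replace a primitive element of the field of coefficients by a new variable, subject to its minimal polynomial. We may then assume that $V$ is a compact open subset of the solution set of an elementary system. By Proposition \ref{staudt}, there is a finitely presented perfect group $\Delta$ and a compact family $\{\rho_\tau\}_{\tau\in V}$ of representations which identifies $V$ with an open subset of $\chi^*(\Delta)$.

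Apply Proposition \ref{surgery} to this family, taking $X$ to have one 1-handle for each generator of $\Delta$ and taking the $r_j$ to be the relators. We obtain a 4-manifold $W$ with $\pi_1(W)=\Delta$ whose boundary $M$ is a homology sphere. Since $H_2(X;\fg_\rho)=0$, the cup product form on $H^2(W,M;\fg_\rho)\cong H_2(W;\fg_\rho)$ is positive definite for each $\rho$ in the family. The surjection $\pi_1(M)\to\Delta$ embeds $V$ in $\chi^*(M)$ as a compact subset. We show that it is open.

It suffices to show that every representation of $\pi_1(M)$ near a member $\rho$ of the family factors through $\Delta$. If not, the curve selection lemma gives an analytic arc $\rho_t$ with $\rho_0=\rho$ which does not factor through $\Delta$ for $t>0$. Regard it as a homomorphism to $G(\RR[[t]])$. Let $k\ge1$ be the largest integer such that it factors through $\Delta$ modulo $t^k$.

Choose a connection $A$ on $W$ which represents this family modulo $t^k$. After adding a multiple of $t^k$, we may assume that near $M$ it is flat to all orders, with holonomy $\rho_t$. Then $F_A=t^k\omega+O(t^{k+1})$, where $\omega$ vanishes near $M$ and is $d_{A_0}$-closed by the Bianchi identity. Since $A|_M$ is flat, $\CS(A|_M)$ does not depend on $t$. But
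$$\CS(A|_M)=\tfrac12\int_W\langle F_A\wedge F_A\rangle=\tfrac12t^{2k}\int_W\langle\omega\wedge\omega\rangle+O(t^{2k+1}).$$
So the class of $\omega$ in $H^2(W,M;\fg_\rho)$ has square zero, and therefore vanishes. Write $\omega=d_{A_0}\eta$ with $\eta$ zero near $M$. Then $A-t^k\eta$ is flat modulo $t^{k+1}$, which contradicts the choice of $k$. Hence $V$ is a union of components of $\chi^*(M)$. By Proposition \ref{hyp}, we may take $M$ to be hyperbolic.

Conversely, let $M$ be a homology sphere. Traces embed the compact space $\chi^*(M)$ in the set of real points of the $SL_2(\CC)$ character variety, which is a real algebraic set. Each real point is the character of a representation into $SU(2)$ or $SL_2(\RR)$ \cite[Proposition III.1.1]{MS}. An irreducible $SU(2)$ character satisfies $|\tr g|<2$ and $\tr[g,h]<2$ for some $g,h$. These open conditions force irreducibility, and cannot hold in $SL_2(\RR)$. So the image of $\chi^*(M)$ is open, and is thus a union of components. \qed

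\section{Further discussion and other examples}

We first deduce Corollary \ref{cor}.

\begin{proof}[Proof of Corollary \ref{cor}]
For (1), apply Theorem \ref{main}(1) to $x_1^3+\dots+x_d^3$ at the origin.

For (2), let $X\subset\mathbb A^n$ be defined by integer polynomials $g_1,\dots,g_m$, and put $P=\sum c_jg_j^2$. By Bertini's theorem we can choose integers $c_j$ so that $P$ has no complex critical point on $\{P=0\}$ outside $X(\CC)$. Every point of $X(\CC)$ is critical, and every critical point near $p$ lies on $\{P=0\}$. So the reduced critical locus of $P$ agrees with $X(\CC)$ near $p$. Now apply Theorem \ref{main}(1).

For (3), suppose that such an isomorphism exists. Since $S_\rho$ has no quadratic terms, there are complex coordinates $(y_1,y_2,z_1,\dots,z_k)$ in which its Jacobian ideal is $\fn^2$, where $\fn=(y_1,y_2)$. Then $S_\rho\in\fn^3$, so $\partial S_\rho/\partial z_j\in\fn^3$ for each $j$. Hence $\fn^2/\fn^3$ is generated by the two elements $\partial S_\rho/\partial y_i$. This is impossible, because it is free of rank three over $\CC\{z\}$.
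\end{proof}

Other choices of $P$ show that all the simple singularities $A_k$, $D_k$, $E_6$, $E_7$, $E_8$ occur as isolated critical points on hyperbolic homology spheres. Part (3) of Theorem \ref{main} and the Nash-Tognoli theorem show that every closed connected smooth manifold, orientable or not, is homeomorphic to a component of some $\chi^*(M)$.

The polynomial $x_1x_2x_3$ shows why Section \ref{tori} is needed. Its critical locus is the union of the three axes, and it does not lie in the square of the ideal of that locus. By Lemma \ref{cs}, the corresponding family of representations extends over no oriented 4-manifold bounded by $M$. So this singularity cannot come from the construction used for Part (3).

Finally, our constructions give no control over the remaining components of $\chi^*(M)$. Determining which spaces occur as the whole of $\chi^*(M)$ is a different problem. It includes the question of whether $\chi^*(M)$ can be empty for a homology sphere other than $S^3$ \cite[Problem 3.105(A)]{Kirby}, which we do not address.

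\begin{thebibliography}{AKMR18}

\bibitem[AD79]{AD}
R.~C. Alperin and R.~K. Dennis.
\newblock $K_2$ of quaternion algebras.
\newblock {\em J. Algebra}, 56:262--273, 1979.

\bibitem[AKMR18]{AKMR}
D.~Auckly, H.~J. Kim, P.~Melvin, and D.~Ruberman.
\newblock Equivariant hyperbolization of 3-manifolds via homology cobordisms.
\newblock arXiv:1804.03777.

\bibitem[Art68]{Artin}
M.~Artin.
\newblock On the solutions of analytic equations.
\newblock {\em Invent. Math.}, 5:277--291, 1968.

\bibitem[BBJ19]{BBJ}
C.~Brav, V.~Bussi, and D.~Joyce.
\newblock A Darboux theorem for derived schemes with shifted symplectic structure.
\newblock {\em J. Amer. Math. Soc.}, 32:399--443, 2019.

\bibitem[BHK23]{BHK}
H.~U. Boden, C.~M. Herald, and P.~Kirk.
\newblock Examples of homology 3-spheres whose Chern-Simons function is not Morse-Bott.
\newblock arXiv:2301.03676.

\bibitem[Blo75]{Bloch}
S.~Bloch.
\newblock $K_2$ of Artinian $\QQ$-algebras, with application to algebraic cycles.
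\newblock {\em Comm. Algebra}, 3:405--428, 1975.

\bibitem[CHW08]{CHW}
G.~Corti\~nas, C.~Haesemeyer, and C.~Weibel.
\newblock $K$-regularity, $cdh$-fibrant Hochschild homology, and a conjecture of Vorst.
\newblock {\em J. Amer. Math. Soc.}, 21:547--561, 2008. arXiv:math/0605367.

\bibitem[Det26]{Det}
R.~Detcherry.
\newblock Small Seifert 3-manifolds with non-reduced $SL_2(\CC)$-character scheme.
\newblock arXiv:2602.08760.

\bibitem[GM90]{GM}
W.~M. Goldman and J.~J. Millson.
\newblock The homotopy invariance of the Kuranishi space.
\newblock {\em Illinois J. Math.}, 34:337--367, 1990.

\bibitem[GT18]{GT}
S.~Gorchinskiy and D.~Tyurin.
\newblock Relative Milnor $K$-groups and differential forms of split nilpotent extensions.
\newblock arXiv:1803.10460.

\bibitem[HP23]{HP}
M.~Heusener and J.~Porti.
\newblock The scheme of characters in $SL_2$.
\newblock {\em Trans. Amer. Math. Soc.}, 376:6283--6313, 2023.

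\bibitem[HS06]{HS}
C.~Huneke and I.~Swanson.
\newblock {\em Integral closure of ideals, rings, and modules}.
\newblock Cambridge University Press, 2006.

\bibitem[Joy15]{Joyce}
D.~Joyce.
\newblock A classical model for derived critical loci.
\newblock {\em J. Differential Geom.}, 101:289--367, 2015.

\bibitem[Kir97]{Kirby}
R.~Kirby, editor.
\newblock Problems in low-dimensional topology.
\newblock In {\em Geometric topology (Athens, GA, 1993)}, pages 35--473. Amer. Math. Soc., 1997.

\bibitem[KK90]{KK}
P.~Kirk and E.~Klassen.
\newblock Chern-Simons invariants of 3-manifolds and representation spaces of knot groups.
\newblock {\em Math. Ann.}, 287:343--367, 1990.

\bibitem[KM17]{KM}
M.~Kapovich and J.~J. Millson.
\newblock On representation varieties of 3-manifold groups.
\newblock {\em Geom. Topol.}, 21:1931--1968, 2017.

\bibitem[MMR94]{MMR}
J.~W. Morgan, T.~Mrowka, and D.~Ruberman.
\newblock {\em The $L^2$-moduli space and a vanishing theorem for Donaldson polynomial invariants}.
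\newblock International Press, 1994.

\bibitem[MS84]{MS}
J.~W. Morgan and P.~B. Shalen.
\newblock Valuations, trees, and degenerations of hyperbolic structures, I.
\newblock {\em Ann. of Math.}, 120:401--476, 1984.

\bibitem[NS89]{NS}
Yu.~P. Nesterenko and A.~A. Suslin.
\newblock Homology of the general linear group over a local ring, and Milnor's $K$-theory.
\newblock {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 53:121--146, 1989.

\bibitem[PR20]{PR}
A.~Parusi\'nski and G.~Rond.
\newblock Algebraic varieties are homeomorphic to varieties defined over number fields.
\newblock {\em Comment. Math. Helv.}, 95:339--359, 2020.

\bibitem[PTVV13]{PTVV}
T.~Pantev, B.~To\"en, M.~Vaqui\'e, and G.~Vezzosi.
\newblock Shifted symplectic structures.
\newblock {\em Publ. Math. IH\'ES}, 117:271--328, 2013.

\bibitem[Sah86]{Sah}
C.-H. Sah.
\newblock Homology of classical Lie groups made discrete, I.
\newblock {\em Comment. Math. Helv.}, 61:308--347, 1986.

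\bibitem[Sul77]{Sul}
D.~Sullivan.
\newblock Infinitesimal computations in topology.
\newblock {\em Publ. Math. IH\'ES}, 47:269--331, 1977.

\bibitem[Tou68]{Tou}
J.-C. Tougeron.
\newblock Id\'eaux de fonctions diff\'erentiables, I.
\newblock {\em Ann. Inst. Fourier}, 18:177--240, 1968.

\bibitem[vdK77]{vdK}
W.~van~der Kallen.
\newblock The $K_2$ of rings with many units.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup.}, 10:473--515, 1977.

\bibitem[Wal70]{Wall}
C.~T.~C. Wall.
\newblock {\em Surgery on compact manifolds}.
\newblock Academic Press, 1970.

\end{thebibliography}

\end{document}
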